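\documentclass[10pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\def\proof{\noindent{\bf Proof. }}
\def\qed{\hfill$\blacksquare$\medskip}
\def\e{\varepsilon}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\C{\mathcal{C}}
\def\M{\mathcal{M}}
\def\Z{\mathcal{Z}}
\def\En{\mathcal{E}}
\def\m{\mathfrak{m}}
\def\en{\mathfrak{e}}
\def\one{\mathbf{1}}
\def\la{\langle}
\def\ra{\rangle}
\newcommand{\wick}[1]{\,{:}#1{:}\,}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sech}{sech}

\begin{document}
\title{The Dashen--Hasslacher--Neveu formula for the kink mass\\ in the $\varphi^4_2$ quantum field theory without cutoffs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
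We study the double-well $\varphi^4$ quantum field in one space dimension at weak coupling. We prove that the difference between the antiperiodic and periodic ground state energies on a circle converges when the length tends to infinity at fixed coupling. The limit is the mass of the kink. It equals the classical energy plus the one-loop correction predicted by Dashen, Hasslacher and Neveu in 1974, up to an error which vanishes as a power of the coupling. It is also the exponential rate of the splitting between the two vacua. The proof combines a translation of the field by the classical solution with doubling inequalities for partition functions. No cluster expansion is used.
\end{abstract}

\section{Introduction}
This paper is devoted to the semiclassical formula for the mass of a quantum soliton. The formula goes back to Dashen, Hasslacher and Neveu \cite{DHN}, and it has become the textbook example of quantization around a nonconstant classical solution; see \cite{Co}.

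The model is a real scalar field with the formal Hamiltonian
\begin{equation}\label{formal}
H=\int \wick{\tfrac12\pi^2+\tfrac12(\partial_x\varphi)^2+\tfrac g4\big(\varphi^2-\tfrac{m^2}{2g}\big)^2}\,dx ,
\end{equation}
Wick ordered with respect to the free field of mass $m$. The classical equation has two constant ground states, joined by a static solution called the kink. Adding to its energy the renormalized zero-point energy of its small oscillations leads to the prediction
\begin{equation}\label{dhn}
M=\frac{m^3}{3g}+m\Big(\frac1{4\sqrt3}-\frac3{2\pi}\Big)+o(1),\qquad g\to0 .
\end{equation}
We choose units in which $m=2$ and put $\e=2g/m^2$. The potential is then $\e^{-1}U(\sqrt\e\,\varphi)$ with $U(u)=\frac12(u^2-1)^2$, and (\ref{dhn}) reads $M=\m+o(1)$, where
\[
\m:=\frac4{3\e}+m_1,\qquad m_1:=\frac1{2\sqrt3}-\frac3\pi .
\]

On a circle of length $L$, the boundary condition $\varphi(x+L)=-\varphi(x)$ forces the presence of a kink. Let $E_L^-$ and $E_L^+$ be the antiperiodic and periodic ground state energies, and let $\Gamma_L$ be the splitting between the two periodic vacua. The usual nonperturbative definitions of the kink mass are
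\begin{equation}\label{mass}
M=\lim_{L\to\infty}\big(E_L^--E_L^+\big)\qquad\mbox{and}\qquad M=-\lim_{L\to\infty}L^{-1}\log\Gamma_L
\end{equation}
(see for instance \cite{RyVi}). The order of the limits is the main difficulty. The terms neglected in (\ref{dhn}) contribute an amount of order $\e L$ to each energy, and $L\to\infty$ is taken first.

The two phases of the model were constructed by Glimm, Jaffe and Spencer \cite{GJS1,GJS2}, and its soliton sectors by Fr\"ohlich \cite{Fr}. Bellissard, Fr\"ohlich and Gidas \cite{BFG} bounded the soliton mass from below by a surface tension and showed that it is of order $1/g$. Their bounds determine neither of the constants in (\ref{dhn}). In a fixed volume, or with a fixed spatial cutoff, Aida \cite{Ai1,Ai2} studied the semiclassical behaviour of the lowest eigenvalue and of tunneling. Stuart \cite{St} identified the correction in (\ref{dhn}) in the quadratic Hamiltonian around the kink, and proved that this Hamiltonian approximates the dynamics with a spatially cut off interaction. To our knowledge, (\ref{dhn}) has not been proved for the theory without cutoffs. We show in Theorem \ref{main} that for small $\e$ both limits in (\ref{mass}) exist, coincide, and satisfy (\ref{dhn}).

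Our starting point is Hepp's method \cite{Hep}, in the form which Ammari and Breteaux \cite{AmBr}, following Ginibre and Velo \cite{GiVe}, developed for bosons with a point interaction. After translation by the classical solution, the remainder beyond the quadratic Hamiltonian is not a small operator. However, its cubic part is dominated, uniformly in $\e$, by the positive quartic part and a quadratic term, and it is small below a cutoff on the size of the fluctuation. We use this idea in imaginary time, where the Weyl operator becomes a Cameron--Martin translation. It gives the partition functions of tori whose sides are small powers of $1/\e$. In this step we also borrow from Laplace's method for Gaussian integrals \cite{ElRo} and from the variational estimates of Barashkov and Gubinelli \cite{BaGu}.

To reach infinite volume we double the sides of the torus repeatedly. Two tools control the errors. The first is a correlation inequality for twisted boundary conditions, proved with duplicate variables as in \cite{Le}. The second is a finite-size criterion for a spectral gap, based on the exchange of space and time. We claim no novelty for the principle of this criterion: we recall a recursion of the same kind from work on the gap of the spin-one Heisenberg chain, although we cannot give a precise reference.

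We treat only the quartic potential, and we do not try to optimize the error. We work with (\ref{mass}) throughout, and do not discuss its identification with the bottom of the spectrum in the sectors of \cite{Fr}.

Section \ref{prel} fixes the notation for Gaussian fields. Sections \ref{quantum} and \ref{classical} describe the quantum and the classical models, and Section \ref{quadr} the quadratic approximation. The finite volume asymptotics are proved in Section \ref{finite} and the mass formula in Section \ref{infinite}. The appendices contain a duality estimate and the two doubling tools.

\section{Preliminaries}\label{prel}
Let $L,T\ge1$ and $a,b\in\{+,-\}$. The torus $(L,T)$ is $\Lambda=[0,L]\times[0,T]$ with the boundary conditions $f(x+L,t)=af(x,t)$ and $f(x,t+T)=bf(x,t)$. We set
\[
\C=(-\Delta+4)^{-1},\qquad \|f\|_\pm=\|\C^{\mp1/2}f\|_2 .
\]
Then $\|f\|_-\le\|f\|_2$, $\|f\|_2^2\le\|f\|_+\|f\|_-$ and $\|f\|_3\le C\|f\|_+$, uniformly in $L,T$. Let $\mu=\mu^{ab}$ be the centered Gaussian measure with covariance $\C$, and $\E=\E^{ab}$ its expectation.

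Wick powers $\wick{\varphi^j}$ are limits of Hermite polynomials in $e^{\Delta/n}\varphi$. The subtracted variance is always that of the free field of mass $2$ \emph{on the plane}, so it does not depend on $L,T,a,b$. It differs from the variance under $\mu$ by $O(e^{-\min(L,T)})$. Put
\[
[F]=\sup_{0<\tau\le1}\tau^{1/8}\|e^{\tau\Delta}F\|_\infty,\qquad \Xi(\varphi)=1+\sum_{j=1}^4[\wick{\varphi^j}] .
\]
We use the following standard facts \cite{Si,DaDe,MoWe}.
\begin{itemize}
\item The approximations converge for the norm $[\,\cdot\,]$ in every $L^r(\mu)$, $r<\infty$, and
\begin{equation}\label{moments}
\E\,\Xi^r\le C_r|\Lambda|,\qquad \|\varphi\|_-\le C|\Lambda|^{1/2}\,\Xi(\varphi).
\end{equation}
\item Let $F=\int_\Lambda\wick{P(\varphi)}$, where $P$ is a quartic polynomial with smooth coefficients, compatible with the boundary conditions, and with constant positive leading coefficient. Then $F$ and $e^{-F}$ belong to every $L^r(\mu)$, $r<\infty$. By hypercontractivity,
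\begin{equation}\label{tail}
\mu(|F|>1)\le C\exp\big(-c\|F\|_{L^2(\mu)}^{-1/2}\big).
\end{equation}
\end{itemize}

\begin{lem}\label{variational}
Let $F$ be as above and let $G$ be an event with $\mu(G)>0$. There is a pair of random fields $(X,w)$, with $X$ of law $\mu$, $w\in H^1$ and $X+w/\sqrt\e\in G$ almost surely, such that
\[
-\e\log\E[\one_Ge^{-F}]\ \ge\ \mathbf E\big[\e F(X+w/\sqrt\e)+\tfrac12\|w\|_+^2\big].
\]
Here $\mathbf E$ is the expectation for the pair, and $F(X+w/\sqrt\e)$ is given by the binomial formula in the Wick powers of $X$.
\end{lem}
\proof
Let $\nu$ be the probability measure proportional to $\one_Ge^{-F}\mu$. Then $-\log\E[\one_Ge^{-F}]=\int F\,d\nu+{\rm Ent}(\nu|\mu)$. Talagrand's inequality \cite{Ta,FeUs} provides a coupling $(X,X+h)$ of $\mu$ and $\nu$ with $\frac12\mathbf E\|h\|_+^2\le{\rm Ent}(\nu|\mu)$. Take $w=\sqrt\e\,h$. Since $\nu\ll\mu$, the regularized Wick powers of both $X$ and $X+h$ converge almost surely along a subsequence. The regularized $h^j$, $j\le4$, converge in $W^{1,1}$, so the binomial formula passes to the limit by Lemma \ref{duality}. \qed

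In all that follows,
\[
\lambda=\e^{-\delta},
\]
and a torus is called \emph{admissible} if $\lambda\le L,T\le\lambda^9$. The constants $c,C>0$ are absolute, and $A\lesssim B$ means $A\le C\lambda^CB$. We fix $\delta>0$ so small that the finitely many expressions $\lambda^C\e^c$ met below tend to zero, and then take $\e$ small. The symbol $o(1)$ refers to $\e\to0$ and is uniform in the other parameters.

\section{The twisted quantum field}\label{quantum}
Let $\omega=(-\partial_x^2+4)^{1/2}$ on $[0,L]$ with boundary sign $a$, and let $W(u)=U(u)-2u^2$. On the corresponding Fock space, (\ref{formal}) is realized as
\[
H_L^a={\rm d}\Gamma(\omega)+\frac1{2\pi}\int_\R\log\big(1-ae^{-L\sqrt{4+\kappa^2}}\big)\,d\kappa+\e^{-1}\int_0^L\wick{W(\sqrt\e\,\varphi(x))}\,dx .
\]
The Wick ordering is that of the line. The second term is the Casimir energy of the free field, which is exponentially small in $L$. Let $\sigma_+=1$, and let $\sigma_-=\sigma$ be the unitary implementing $\varphi\to-\varphi$. On the torus we write $V=\e^{-1}\int_\Lambda\wick{W(\sqrt\e\,\varphi)}$.

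The following facts belong to the classical theory of the $P(\varphi)_2$ model \cite{Si,GRS,HK}. Antiperiodic conditions only shift the Fourier lattice by half a step, and the proofs are unchanged.

\begin{prop}\label{standard}
(i) $H_L^a$ is essentially self-adjoint, bounded below and commutes with $\sigma$. The operator $e^{-TH_L^a}$ is trace class for $T>0$.

\noindent(ii) We have $Z^{ab}(L,T):=\Tr\big(\sigma_be^{-TH_L^a}\big)=Z_0^{ab}\,\E^{ab}[e^{-V}]$, where
\[
\log Z_0^{ab}=\frac{LT}{8\pi}\sum_{(i,j)\ne(0,0)}a^ib^j\int_0^\infty e^{-4\tau-(i^2L^2+j^2T^2)/4\tau}\,\frac{d\tau}{\tau^2}.
\]
(iii) Let $\nu_T$ be the Gaussian measure of covariance $(2\omega)^{-1}$ on the periodic circle of length $T$. On $L^2(\nu_T)$, the operator $e^{-sH_T^+}$ has a nonnegative kernel $\mathsf k_s$. If $\varphi_x=\varphi(x,\cdot)$, then on the torus $(2\ell,T)$ we have, for bounded measurable $F$,
\[
Z_0^{a+}\,\E^{a+}\big[F(\varphi_x,\varphi_{x+\ell})e^{-V}\big]=\iint F(\zeta,\zeta')\,\mathsf k_\ell(\zeta,\zeta')\,\mathsf k_\ell(\zeta',a\zeta)\,d\nu_Td\nu_T .
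\]
(iv) If $L/T$ is a power of $2$, then $Z^{ab}(L,T)$ is the limit of the partition functions of the nearest-neighbour lattice approximations. The Wick constant and the normalization per site are those of the free field on the infinite lattice.
\end{prop}

By (ii), $Z^{ab}(L,T)=Z^{ba}(T,L)>0$, and $Z_0^{ab}=1+o(1)$ on admissible tori. We abbreviate $Z=Z^{++}$ and $Y=Z^{-+}$, so that
\begin{equation}\label{channels}
Z(L,T)=\Tr e^{-TH_L^+}=\Tr e^{-LH_T^+},\qquad Y(L,T)=\Tr e^{-TH_L^-}=\Tr\big(\sigma e^{-LH_T^+}\big).
\end{equation}
Let $E_L^\pm$ be the lowest eigenvalue of $H_L^\pm$, and write $E_L=E_L^+$. Since $0<Y\le Z$, we have $E_L^-\ge E_L$, and $E_L$ is attained in the even subspace $\sigma=1$. We denote by $E_L+\Gamma_L$ the lowest eigenvalue of $H_L^+$ in the odd subspace.

\section{The classical kink}\label{classical}
Consider the energy
\[
\En(u)=\int_0^L\big(\tfrac12u'^2+U(u)\big)\,dx
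\]
on functions with boundary sign $a$, and let $\en_a$ be its minimum. For $a=+$ we have $\en_+=0$, and we put $\M=\{1,-1\}$. For $a=-$ we let $\M$ be the set of translates $k_\alpha=k(\cdot-\alpha)$ of the minimizer $k$ in the next lemma.

\begin{lem}\label{kink}
For large $L$ we have $|\en_--\frac43|\le2e^{-L/2}$. There is an antiperiodic minimizer $k$ such that
\[
k''=U'(k),\qquad|k|\le1,\qquad\sup_{|x|\le L/2}|k(x)-\tanh x|\le Ce^{-L/4}.
\]
For both signs $a$,
\begin{equation}\label{coer1}
\min\{1,\dist_{L^2}(u,\M)^2\}\le CL\,\big(\En(u)-\en_a+e^{-L/2}\big).
\end{equation}
\end{lem}
\proof
If $a=+$ and $\En(u)$ is small, then $|u|$ is close to $1$ somewhere, and the bound $\En\ge\int|u'||1-u^2|$ prevents $u$ from vanishing. Hence $\dist(u,\M)^2\le2\En(u)$.

Let $a=-$. Put $A=\min\{1,\max|u|\}$ and $\gamma=1-A^2$. Choose $x_0$ with $u(x_0)=-A$, so that $u(x_0+L)=A$. On $I=[x_0,x_0+L]$ let $f=u'-(1-u^2)$. Bogomol'nyi's identity \cite{Bo} gives
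\begin{equation}\label{bogo}
\En(u)=\tfrac12\|f\|_2^2+2A-\tfrac23A^3\ \ge\ \tfrac12\|f\|_2^2+\tfrac43-2\gamma^2 .
\end{equation}
If $\gamma>0$, then $1-u^2\ge\gamma$ everywhere. Using $\sqrt{v^2-\gamma^2}\ge v-\gamma^2/v$ for $v\ge\gamma$, we get
\[
\En(u)\ge\frac{L\gamma^2}2+\int_{-A}^A\sqrt{(1-s^2)^2-\gamma^2}\,ds\ \ge\ \frac43+\gamma^2\Big(\frac L2-2-\log\frac4\gamma\Big).
\]
Thus either $\gamma^2\le e^{-L/2}$ or $\gamma^2\le\En(u)-\frac43$. With (\ref{bogo}), this proves $\en_-\ge\frac43-2e^{-L/2}$. The trial function $\tanh x/\tanh(L/2)$ on $[-L/2,L/2]$ gives $\en_-\le\frac43+Ce^{-L}$.

Suppose now that $\theta=\max\{\En(u)-\frac43,e^{-L/2}\}$ is small. Then $\gamma^2\le\theta$ and $\|f\|_2^2\le6\theta$. Let $\alpha\in I$ be a zero of $u$, and set $r=u-\tanh(\cdot-\alpha)$. We have
\[
r'=f-\big(2\tanh(\cdot-\alpha)+r\big)r,\qquad r(\alpha)=0 .
\]
As long as $|r|\le1$, Duhamel's formula gives $|r(x)|\le4\big|\int_\alpha^xe^{-|x-x'|}|f(x')|\,dx'\big|\le C\sqrt\theta$. By continuity this bound holds on all of $I$. In particular, $|\tanh(\cdot-\alpha)|\ge1-C\sqrt\theta$ at both ends of $I$. By antiperiodicity, the bound $|r|\le C\sqrt\theta$ therefore also holds on $[\alpha-L/2,\alpha+L/2]$.

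A minimizer exists by the direct method, and truncation shows that it is bounded by $1$. The preceding estimate, with $\theta=e^{-L/2}$, shows that one of its translates $k$ has the stated properties. Comparing $u$ with $k_\alpha$ gives (\ref{coer1}). \qed

The equation for $k$ shows that each of its derivatives is bounded uniformly in $L$. We regard the elements of $\M$ as time-independent functions on $\Lambda$, and define the action
\[
S(w)=\int_\Lambda\big(\tfrac12|\nabla w|^2+U(w)\big).
\]

\begin{cor}\label{coer}
On an admissible torus with $b=+$, the excess $s=S(w)-T\en_a$ is nonnegative, and
\[
\min\{1,\dist_{L^2(\Lambda)}(w,\M)^2\}\lesssim s+e^{-\lambda/2}.
\]
\end{cor}
\proof
We have $s=\int_0^T(\En(w(t))-\en_a)\,dt+\frac12\|\partial_tw\|_2^2$. Hence $\En(w(t_0))-\en_a\le s$ for some $t_0$, and $\|w(t)-w(t_0)\|_2^2\le2Ts$ for all $t$. Apply (\ref{coer1}) to $w(t_0)$. \qed

\section{Quadratic approximation}\label{quadr}
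In this section and the next, the torus is admissible and $b=+$. Let $k\in\M$ and write $\varphi=k/\sqrt\e+\eta$. In the Cameron--Martin formula the terms linear in $\eta$ cancel, because $k''=U'(k)$. Thus, for bounded measurable $F$,
\begin{equation}\label{shift}
\E\big[F(\varphi)e^{-V(\varphi)}\big]=e^{-T\en_a/\e}\,\E\big[F(k/\sqrt\e+\eta)\,e^{-Q(\eta)-R(\eta)}\big],
\end{equation}
where $\eta$ has law $\mu$ and
\[
Q=-\frac12\int_\Lambda q\wick{\eta^2},\quad q=6(1-k^2)\ge0,\qquad
R=\int_\Lambda\Big(2\sqrt\e\,k\wick{\eta^3}+\frac\e2\wick{\eta^4}\Big).
\]
Note that $|R|\lesssim\sqrt\e\,\Xi$ by Lemma \ref{duality}. For $a=+$ we have $Q=0$. For $a=-$, translation invariance produces a zero mode, whose coordinate is
\[
\xi_1(\eta)=\la\eta,\C^{-1}k'\ra/\|k'\|_+ .
\]

\begin{lem}\label{gauss}
Let $a=-$. There is a number $D\ge0$ with $D=-m_1T+O(\log T)$ such that
\[
c\,e^D\le\E\big[\one_{|\xi_1|\le1}\,e^{-pQ}\big]\le Ce^D\qquad\mbox{for }1\le p\le1+T^{-3}.
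\]
\end{lem}
\proof
Let $\beta_1\ge\beta_2\ge\dots$ be the eigenvalues of $\C^{1/2}q\,\C^{1/2}$. The nonzero ones are those of $B=q^{1/2}\C q^{1/2}$. In Fourier series with respect to $t$, the operator $B$ is a direct sum over $\kappa\in\frac{2\pi}T\mathbb Z$ of operators on $L^2(-L/2,L/2)$ with kernels
\[
q(x)^{1/2}\sum_{j\in\mathbb Z}(-1)^j\frac{e^{-\omega|x-x'+jL|}}{2\omega}\,q(x')^{1/2},\qquad\omega=\sqrt{4+\kappa^2}.
\]
Let $B_\infty$ be the direct sum of the operators $6\sech x\,(-\partial_x^2+\omega^2)^{-1}\sech x$ on $L^2(\R)$. By Lemma \ref{kink}, $|q^{1/2}-\sqrt6\sech|\le Ce^{-L/8}$ on $[-L/2,L/2]$. Hence the kernels of the two blocks differ in $L^2(\R^2)$ by at most $CLe^{-L/8}/\omega$, and
\begin{equation}\label{HS}
\|B-B_\infty\|_{\rm HS}\lesssim e^{-\lambda/8}.
\end{equation}
The P\"oschl--Teller operator $-\partial_x^2-v(v+1)\sech^2x$ has the eigenvalues $-(v-n)^2$, for integers $0\le n<v$. By the Birman--Schwinger principle, the eigenvalues of $B_\infty$ are therefore
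\[
\frac6{(\omega+n)(\omega+n+1)},\qquad n\ge0,\quad\kappa\in\tfrac{2\pi}T\mathbb Z .
\]
The largest is $1$, all the others are at most $1-cT^{-2}$, and the sum of their squares is at most $CT$. By the Hoffman--Wielandt inequality, the $\ell^2$ distance between the ordered eigenvalues of $B$ and $B_\infty$ is bounded by (\ref{HS}). So $\beta_2\le1-cT^{-2}$ and $\sum\beta_n^2\le CT$. Since $\C^{-1}k'=qk'$, we have $\beta_1=1$, with eigenvector $\C^{-1/2}k'$.

In the eigenbasis, $Q=-\frac12\sum\beta_n(\xi_n^2-1)+o(1)$, with independent standard Gaussian variables $\xi_n$. The last term is a constant due to our Wick convention. The expectation in the lemma is thus comparable to $e^{D(p)}$, where
\[
D(p)=-\frac12\sum_{n\ge2}\big(\log(1-p\beta_n)+p\beta_n\big)\ge0 .
\]
On the given interval $0\le D'(p)\le CT^2\sum\beta_n^2\le CT^3$. Hence $D(p)=D+O(1)$ with $D=D(1)$.

By (\ref{HS}), replacing $B$ by $B_\infty$ changes $D$ by $o(1)$. The block $\kappa=0$, without its top eigenvalue, contributes $O(1)$. For $\kappa\ne0$ the sum over $n$ telescopes, and we obtain
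\[
D=\sum_{\kappa>0}F(\kappa)+O(1),\qquad F(\kappa)=\sum_{j=1}^2\Big(\log\frac{\omega+j}{\omega-j}-\frac{2j}\omega\Big).
\]
The function $F$ is positive and decreasing, with a logarithmic singularity at $0$. Therefore the sum equals $\frac T{2\pi}\int_0^\infty F+O(\log T)$. For $j=2\sin\theta$, differentiation in $j$ gives
\[
\int_0^\infty\Big(\log\frac{\omega+j}{\omega-j}-\frac{2j}\omega\Big)d\kappa=4(\sin\theta-\theta\cos\theta).
\]
Taking $\theta=\pi/6$ and $\theta=\pi/2$, we find $\int_0^\infty F=6-\pi/\sqrt3=-2\pi m_1$. \qed

\section{Asymptotics in finite volume}\label{finite}
The purpose of this section is to prove the following proposition.

\begin{prop}\label{laplace}
Uniformly on admissible tori,
\[
Z(L,T)=2+o(1),\qquad Y(L,T)\le\e^{-C}e^{-\m T}.
\]
\end{prop}

The proof rests on two lemmas. The first discards the fields far from $\M$, and the second controls the remainder $R$ near $\M$. We write $\A(w)=\|w\|_+^2+\|w\|_4^4$, and $\dist_-$ for the distance in the norm $\|\cdot\|_-$.

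\begin{lem}\label{far}
For $G=\{\dist_-(\sqrt\e\,\varphi,\M)>\e^{1/8}\}$ we have
\[
\E[\one_Ge^{-V}]\le\exp\big(-T\en_a/\e-\e^{-1/2}\big).
\]
\end{lem}
\proof
Take $(X,w)$ from Lemma \ref{variational} with $F=V$, and let $\Xi=\Xi(X)$ and $s=S(w)-T\en_a$. The binomial formula gives
\[
J:=\e V(X+w/\sqrt\e)+\tfrac12\|w\|_+^2=S(w)+\sum_{j=1}^4\frac{\e^{j/2}}{j!}\la\wick{X^j},W^{(j)}(w)\ra .
\]
We have $1+\A(w)\lesssim1+s$. By (\ref{poly}), the absolute value of the sum is $\lesssim\sqrt\e\,\Xi\,(1+s)^{13/16}$. Young's inequality then yields
\[
J\ge T\en_a+s/2-C\lambda^C\sqrt\e\,\Xi^6 .
\]
On the other hand,\[
\e^{1/8}\le\sqrt\e\,\|X\|_-+\min\{1,\dist_{L^2}(w,\M)\},
\]
so Corollary \ref{coer} and (\ref{moments}) give $\e^{1/4}\lesssim s+\e\,\Xi^2$. Taking expectations, we get
\[
\mathbf EJ\ge T\en_a+c\lambda^{-C}\e^{1/4}-C\lambda^C\sqrt\e\ge T\en_a+\sqrt\e .
\]
Lemma \ref{variational} concludes the proof. \qed

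\begin{lem}\label{near}
Let $\rho=\e^{1/10}$ and $1\le r\le\lambda^{28}$. For every $k\in\M$,
\[
\E\big[\one_{\|\sqrt\e\,\eta\|_-\le\rho}\ e^{-rR}\big]\le e .
\]
\end{lem}
\proof
Take $(X,w)$ from Lemma \ref{variational} with $F=rR$. It suffices to show that $\mathbf E[J_0+rJ_1]\ge-\e$, where
\begin{align*}
J_0&=\tfrac12\|w\|_+^2+r\int_\Lambda\big(2kw^3+\tfrac12w^4\big),\\
J_1&=\e^{1/2}\la X,6kw^2+2w^3\ra+\e\la\wick{X^2},6kw+3w^2\ra+\e^{3/2}\la\wick{X^3},2k+2w\ra+\tfrac12\e^2\la\wick{X^4},1\ra .
\end{align*}
By (\ref{poly}), with $\A=\A(w)$,
\begin{equation}\label{J1}
|J_1|\lesssim\sqrt\e\,\Xi\,(\A+\e),\qquad|J_1|\lesssim\Xi\,(1+\A)^{13/16}.
\end{equation}
Since $|k|\le1$, the quartic term dominates the cubic one up to a quadratic term: $2|kw^3|\le\frac14w^4+4w^2$. Thus
\begin{equation}\label{cubic}
J_0\ge\tfrac12\|w\|_+^2+\tfrac r4\|w\|_4^4-4r\|w\|_2^2 .
\end{equation}

Suppose first that $\Xi\le\e^{-1/4}$. Then $\|w\|_-\le\rho+\sqrt\e\|X\|_-\le2\rho$. If $\|w\|_+\ge32r\rho$, we have
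\[
4r\|w\|_2^2\le8r\rho\|w\|_+\le\tfrac14\|w\|_+^2,
\]
and we use (\ref{cubic}). If $\|w\|_+<32r\rho$, we use instead
\[
2r\|w\|_3^3\le Cr^2\rho\|w\|_+^2\le\tfrac14\|w\|_+^2 .
\]
In both cases $J_0\ge\A/4$. The first bound in (\ref{J1}) gives $r|J_1|\le(\A+\e)/4$, so that $J_0+rJ_1\ge-\e/4$.

If $\Xi>\e^{-1/4}$, we combine (\ref{cubic}), the inequality $\|w\|_2^2\lesssim\A^{1/2}$ and the second bound in (\ref{J1}). Young's inequality gives $J_0+rJ_1\ge-C\lambda^C\Xi^6$. Finally,
\[
\E\big[\Xi^6\one_{\Xi>\e^{-1/4}}\big]\le\e^2\,\E\,\Xi^{14}\lesssim\e^2 ,
\]
and the claim follows. \qed

\noindent{\bf Proof of Proposition \ref{laplace}.}
Let $a=+$. The two events $\|\sqrt\e\,\varphi\mp1\|_-\le\e^{1/8}$ are disjoint, and the complement of their union contributes $o(1)$ by Lemma \ref{far}. By (\ref{shift}), each of them contributes $\E[\one_{\|\sqrt\e\eta\|_-\le\e^{1/8}}e^{-R}]$. This is at most $e^{1/\lambda}$, by H\"older's inequality and Lemma \ref{near} with $r=\lambda$. It is at least $1-o(1)$, because $|R|+\sqrt\e\|\eta\|_-\lesssim\sqrt\e\,\Xi$. Hence $Z=2+o(1)$.

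Let $a=-$, and suppose that $\|\sqrt\e\,\varphi-k_{\alpha_0}\|_-\le\e^{1/8}$ for some $\alpha_0\in[0,2L]$. The function
\[
g(\alpha)=\la\sqrt\e\,\varphi-k_\alpha,\C^{-1}k_\alpha'\ra
\]
satisfies $|g(\alpha_0)|\lesssim\e^{1/8}$. For $|\alpha-\alpha_0|\le\e^{1/9}$ we have
\[
\|\sqrt\e\,\varphi-k_\alpha\|_-\lesssim\e^{1/9},\qquad\big|g'(\alpha)-\|k'\|_+^2\big|\lesssim\e^{1/9},
\]
and $c\le\|k'\|_+\lesssim1$. Therefore $g$ has a zero within distance $\e^{1/9}/2$ of $\alpha_0$. At the point $\alpha\in\e\mathbb Z$ nearest to this zero, $|g(\alpha)|\lesssim\e$. The field $\eta=\varphi-k_\alpha/\sqrt\e$ then satisfies $\|\sqrt\e\,\eta\|_-\le\rho$, and $|\xi_1(\eta)|\le1$ for the coordinate associated with $k_\alpha$.

At most $3L/\e$ values of $\alpha$ occur. Lemma \ref{far}, translation invariance and (\ref{shift}) give
\[
Y\le2e^{-T\en_-/\e}\Big(1+\frac{3L}\e\,\E\big[\one_{|\xi_1|\le1}\one_{\|\sqrt\e\eta\|_-\le\rho}\,e^{-Q-R}\big]\Big).
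\]
Apply H\"older's inequality with $p=1+T^{-3}$ and $r=1+T^3$. By Lemmas \ref{gauss} and \ref{near}, the expectation is at most $Ce^D$. Since $T|\en_--\frac43|/\e=o(1)$, the bound on $Y$ follows. \qed

\section{Mass of the kink}\label{infinite}
We can now state the main result.

\begin{thm}\label{main}
There are $\delta,\e_0>0$ such that, for $0<\e<\e_0$, the limits
\[
M(\e)=\lim_{L\to\infty}\big(E_L^--E_L^+\big)=-\lim_{L\to\infty}\frac1L\log\Gamma_L
\]
exist and coincide, and
\[
\Big|M(\e)-\frac4{3\e}-\frac1{2\sqrt3}+\frac3\pi\Big|\le\e^\delta .
\]
The same bound holds with $E_L^--E_L^+$ in place of $M(\e)$, for every $L\ge\e^{-2}$.
\end{thm}

Three lemmas precede the proof. We use the normalized partition functions
\[
z(L,T)=e^{LE_T}Z(L,T),\qquad y(L,T)=e^{LE_T}Y(L,T).
\]

\begin{lem}\label{doublet}
Let $T\ge2\lambda$ and $s\ge T$. The eigenvalues of $H_T^+$ other than the lowest even one and the lowest odd one contribute at most $2e^{-s/\lambda}$ to $\Tr e^{-s(H_T^+-E_T)}$. In particular,
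\begin{equation}\label{twolevel}
|z(s,T)-1-e^{-s\Gamma_T}|\le2e^{-s/\lambda},\qquad|y(s,T)-1+e^{-s\Gamma_T}|\le2e^{-s/\lambda},
\end{equation}
and $1\le z(s,T)\le3$. Moreover,
\begin{equation}\label{extensive}
T\,|E_{2T}-2E_T|\le e^{-4T/\lambda}.
\end{equation}
\end{lem}
\proof
Let $\mathbf H_L$ be the direct sum of the restrictions of $H_L^+$ and $H_L^-$ to their even subspaces. Its lowest eigenvalue is $E_L$, and
\[
\Z(L,T):=\Tr e^{-T\mathbf H_L}=\frac12\sum_{a,b}Z^{ab}(L,T)
\]
is symmetric in $L$ and $T$. We have $Z^{+-}(L,T)=Y(T,L)$ and $0<Z^{--}\le Y$. Hence $\Z=1+o(1)$ on admissible tori, by Proposition \ref{laplace}. Lemma \ref{criterion} therefore applies to every $\tau\in[\lambda,2\lambda)$. It gives, for all $T\ge2\lambda$,
\begin{equation}\label{xbound}
x(T,s):=\Tr e^{-s(\mathbf H_T-E_T)}-1\le e^{-4s/\lambda},\qquad s\ge T/2 .
\end{equation}
The identity $\Z(2T,T)=\Z(T,2T)$ now yields (\ref{extensive}).

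Let $z_{\rm e}(s)$ and $z_{\rm o}(s)$ be the even and odd parts of $\Tr e^{-s(H_T^+-E_T)}$. Their difference is $y(s,T)>0$, and $1\le z_{\rm e}(s)\le1+x(T,s)$. Since $Z^{--}>0$, the even subspace carries at least half of $\Tr e^{-TH_T^-}$. Thus $y(T,T)\le2x(T,T)$, and
\[
1-2e^{-4T/\lambda}\le z_{\rm o}(T)\le e^{-T\Gamma_T/2}z_{\rm o}(T/2)\le e^{-T\Gamma_T/2}\big(1+e^{-2T/\lambda}\big).
\]
It follows that $e^{-T\Gamma_T}\ge1-6e^{-2T/\lambda}$, and then
\[
z_{\rm o}(T)-e^{-T\Gamma_T}\le7e^{-2T/\lambda}\le e^{-T/\lambda}.
\]
Raising the remaining odd eigenvalues of $e^{-T(H_T^+-E_T)}$ to the power $s/T$ gives $z_{\rm o}(s)-e^{-s\Gamma_T}\le e^{-s/\lambda}$. Together with (\ref{xbound}), this proves the lemma. \qed

From now on we write
\[
\m_\pm=\m\pm C_1\lambda^{-2}|\log\e| ,
\]
where the absolute constant $C_1$ will be increased finitely many times.

\begin{lem}\label{upper}
For all $T\ge\lambda^2$ we have $\Gamma_T\le e^{-\m_-T}$.
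\end{lem}
\proof
By Lemmas \ref{correl} and \ref{doublet},
\begin{equation}\label{double}
y(2L,T)\le3\,y(L,T)\qquad\mbox{for }L=2^jT,\ j\ge0 .
\end{equation}
The first expression for $Y$ in (\ref{channels}) gives $Y(2T,2T)\le Y(2T,T)^2$. With (\ref{extensive}) and (\ref{double}), we get
\[
y(2T,2T)\le2\,y(2T,T)^2\le18\,y(T,T)^2 .
\]
Write $T=2^nT_1$ with $T_1\in[\lambda^2,2\lambda^2)$. Proposition \ref{laplace} gives
\[
y(T_1,T_1)\le3\,Y(T_1,T_1)/Z(T_1,T_1)\le\e^{-C}e^{-\m T_1}.
\]
By iteration, $y(T,T)\le(18\,y(T_1,T_1))^{2^n}\le e^{-\m_-T}$.

Choose $L=2^jT$ in $[T^2/\e,2T^2/\e)$. Then $3^j\le(2T/\e)^2$ and $e^{-L/\lambda}\le e^{-\lambda T/\e}$. By (\ref{twolevel}) and (\ref{double}),
\[
1-e^{-L\Gamma_T}\le y(L,T)+2e^{-L/\lambda}\le(3T/\e)^2e^{-\m_-T}=o(1).
\]
Hence $\Gamma_T\le18\,\e^{-1}e^{-\m_-T}$. Since $T\ge\lambda^2$, the prefactor is absorbed by increasing $C_1$. \qed

\begin{lem}\label{lower}
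For $\lambda^2\le T\le4\lambda^2$ we have $\Gamma_T\ge\e^Ce^{-\m T}$.
\end{lem}
\proof
Let $\ell=\lambda^8$ and $L=T^2/\e$. We compare the torus $(L,T)$ with the admissible torus $(2\ell,T)$. Proposition \ref{laplace} and Lemma \ref{doublet} show that $c\le e^{2\ell E_T}\le C$.

Let $K_s=e^{sE_T}\mathsf k_s$. Lemmas \ref{doublet} and \ref{upper} give
\[
\|K_{L-\ell}-K_\ell\|_{\rm HS}^2\le(L\Gamma_T)^2+2e^{-2\ell/\lambda}\le Ce^{-2\lambda^7}.
\]
So the set $\B=\{(\zeta,\zeta'):K_{L-\ell}<\frac12K_\ell\}$ satisfies $\iint_\B K_\ell^2\le Ce^{-2\lambda^7}$. Since the kernels are nonnegative,
\[
y(L,T)=\iint K_{L-\ell}(\zeta,\zeta')K_\ell(\zeta',-\zeta)\ge\frac12\iint_{\B^c}K_\ell(\zeta,\zeta')K_\ell(\zeta',-\zeta).
\]
On the torus $(2\ell,T)$ put $\Pi\varphi=(\varphi_{\ell/2},\varphi_{3\ell/2})$. By Proposition \ref{standard}(iii), the last two bounds become
\begin{equation}\label{glue}
\E^{++}\big[\one_\B(\Pi\varphi)e^{-V}\big]\le Ce^{-2\lambda^7},\qquad y(L,T)\ge c\,\E^{-+}\big[\one_{\B^c}(\Pi\varphi)e^{-V}\big].
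\end{equation}

For both boundary conditions, (\ref{tail}) gives $\mu(R>1)\le e^{-\lambda^7}$. Applying (\ref{shift}) with $k=1$ to the first bound in (\ref{glue}), we obtain
\[
\mu^{++}\big(\Pi(\e^{-1/2}+\eta)\in\B\big)\le Ce^{-\lambda^7}.
\]
Now let $k$ be the antiperiodic minimizer centered at $0$. By Lemma \ref{kink}, $k=1+O(e^{-\ell/2})$ at $x=\ell/2$ and at $x=3\ell/2$. Under either $\mu^{++}$ or $\mu^{-+}$, the Fourier mode $\kappa$ of $\Pi\eta$ has the covariance matrix $(2\omega)^{-1}(I+O(e^{-\omega\ell}))$. We compare each of the two laws with $\nu_T\otimes\nu_T$, translated by $\e^{-1/2}$, using the formula for Gaussian relative entropy and Pinsker's inequality. This shows that the law of $\Pi(k/\sqrt\e+\eta)$ under $\mu^{-+}$ and that of $\Pi(\e^{-1/2}+\eta)$ under $\mu^{++}$ are within $e^{-c\ell}$ in total variation. Consequently
\[
\mu^{-+}(N)\le Ce^{-\lambda^7}\qquad\mbox{for}\qquad N=\{\Pi(k/\sqrt\e+\eta)\in\B\}\cup\{R>1\}.
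\]

Use H\"older's inequality with $p=1+T^{-3}$ and $r=1+T^3\le65\lambda^6$. Lemma \ref{gauss} gives
\[
\E^{-+}\big[\one_{N^c}\one_{|\xi_1|\le1}\,e^{-Q}\big]\ge c\,e^D-Ce^D\mu^{-+}(N)^{1/r}\ge\tfrac c2\,e^D .
\]
The second bound in (\ref{glue}) and (\ref{shift}) now yield
\[
y(L,T)\ge c\,e^{-T\en_-/\e+D}\ge\e^Ce^{-\m T}.
\]
Finally, $y(L,T)\le L\Gamma_T+2e^{-\lambda T/\e}$ by (\ref{twolevel}), which proves the claim. \qed

\noindent{\bf Proof of Theorem \ref{main}.}
For $T\ge\lambda^2$ put
\[
d(T)=-\log\Gamma_T,\qquad\vartheta(T)=\frac{d(2T)-d(T)}T .
\]
Suppose that
\begin{equation}\label{hyp}
d(T')\le2T'/\e\qquad\mbox{for }T'\in\{T,2T\}.
\end{equation}
Let $T^2/\e\le L\le4T^2/\e$. Then $L\Gamma_{T'}=o(1)$ by Lemma \ref{upper}, and $e^{-L/\lambda}\le e^{-\lambda T/\e}$. So (\ref{twolevel}) and (\ref{extensive}) give, for $T'\in\{T,2T\}$,
\begin{equation}\label{ident}
y(L,T')=(1+o(1))L\Gamma_{T'},\qquad z(L,T')=2+o(1),\qquad L\,|E_{2T'}-2E_{T'}|=o(1).
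\end{equation}
The function $T\mapsto Y(L,T)=\Tr e^{-TH_L^-}$ is log-convex, so that
\[
Y(L,2T)^3\le Y(L,T)^2\,Y(L,4T).
\]
With (\ref{twolevel}) and (\ref{ident}), this becomes
\[
L\Gamma_{4T}+2e^{-\lambda T/\e}\ \ge\ y(L,4T)\ \ge\ (1-o(1))\,L\,\Gamma_{2T}^3/\Gamma_T^2 .
\]
By (\ref{hyp}), $\Gamma_{2T}^3/\Gamma_T^2\ge e^{-12T/\e}$. Hence $\Gamma_{4T}\ge\frac12\Gamma_{2T}^3/\Gamma_T^2$, and therefore
\begin{equation}\label{monotone}
\vartheta(2T)+\frac1{2T}\le\vartheta(T)+\frac1T .
\end{equation}

Fix $T_1\in[\lambda^2,2\lambda^2)$. For $C_1$ large enough, Lemmas \ref{upper} and \ref{lower} give $d(T_1)\le\m_+T_1$ and $\vartheta(T_1)+1/T_1\le\m_+$. Since $\m_+\le2/\e$, induction shows that (\ref{hyp}) and (\ref{monotone}) hold for all $T=2^nT_1$, together with
\begin{equation}\label{both}
\m_-T\le d(T)\le\m_+T,\qquad\vartheta(T)+1/T\le\m_+ .
\end{equation}
Along this sequence, $\vartheta(T)+1/T$ decreases to a limit $M$. We have
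\begin{equation}\label{telescope}
d(2^nT_1)=d(T_1)+\sum_{j<n}2^jT_1\,\vartheta(2^jT_1).
\end{equation}
So $d(T)/T$ has the same limit along the sequence, and $\m_-\le M\le\m_+$.

It remains to relate $M$ to the energies. By the spectral theorem,
\[
-\frac1T\log Y(L,T)\le E_L^-\le\frac1T\log\frac{Y(L,T)}{Y(L,2T)},
\]
and the same holds for $Z$ and $E_L^+$. Given $L\ge\e^{-2}$, choose $T=2^nT_1$ such that $T^2/\e\le L\le4T^2/\e$. Then (\ref{ident}) gives $E_L^+=LE_T/T+O(1/T)$, and
\begin{equation}\label{final}
\frac{d(T)-\log L-C}T\ \le\ E_L^--E_L^+\ \le\ \vartheta(T)+\frac CT .
\end{equation}
Both bounds tend to $M$ as $L\to\infty$. Thus $E_L^--E_L^+\to M$, and in particular $M$ does not depend on $T_1$. By (\ref{both}) and (\ref{final}), for all $L\ge\e^{-2}$,
\[
|E_L^--E_L^+-\m|\le C_1\e^{2\delta}|\log\e|+C\frac{\log L}{\sqrt{\e L}}\le\e^\delta .
\]

Finally, let $T\to\infty$ through arbitrary real values, and write $T=2^nT_1$ with $T_1\in[\lambda^2,2\lambda^2)$. The left inequality in (\ref{final}), with $L=T^2/\e$, gives $\limsup d(T)/T\le M$. Since $\vartheta(T')+1/T'\ge M$ for all $T'\ge\lambda^2$, (\ref{telescope}) gives $d(T)\ge M(T-T_1)-n$. Hence $d(T)/T\to M$. \qed

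\appendix
\begin{center}{\bf\Large Appendix}\end{center}

\section{A duality estimate}
\begin{lem}\label{duality}
If $F$ and $f\in W^{1,1}$ have the same boundary signs, then
\[
|\la F,f\ra|\le C\,[F]\,\big(\|f\|_1+\|f\|_1^{3/4}\|\nabla f\|_1^{1/4}\big).
\]
In particular, on an admissible torus, if $|h|+|\nabla h|\le C$ and $0\le n\le3$, then
\begin{equation}\label{poly}
|\la F,hw^n\ra|\lesssim[F]\,\min\big\{(1+\A(w))^{13/16},\ \A(w)^{\min(n,2)/2}\big\}.
\end{equation}
\end{lem}
\proof
For $0<\tau\le1$ write $F=e^{\tau\Delta}F-\int_0^\tau\Delta e^{s\Delta}F\,ds$. We have $\|\nabla e^{s\Delta}F\|_\infty\le Cs^{-5/8}[F]$, so an integration by parts gives
\[
|\la F,f\ra|\le C[F]\big(\tau^{-1/8}\|f\|_1+\tau^{3/8}\|\nabla f\|_1\big).
\]
Choose $\tau^{1/2}=\min\{1,\|f\|_1/\|\nabla f\|_1\}$ to get the first claim.

For $f=hw^n$, H\"older's inequality gives $\|f\|_1\lesssim(1+\A)^{3/4}$ and $\|f\|_1+\|\nabla f\|_1\lesssim\A^{\min(n,2)/2}$. When $n=3$, the latter follows from $\|w^3\|_1+\|w^2\nabla w\|_1\le2\|w\|_4^2\|w\|_+$. These bounds imply (\ref{poly}). \qed

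\section{A correlation inequality}
\begin{lem}\label{correl}
If $L/T$ is a power of $2$, then $Y(2L,T)\le Z(L,T)\,Y(L,T)$.
\end{lem}
\proof
By Proposition \ref{standard}(iv), it suffices to prove the inequality on the lattice. Both sides involve the same number of sites, so the normalizations cancel. The lattice model has an even single-site weight $\varrho(\varphi_i)$ with quartic decay, which is the same on all tori. Its bond weights are $e^{\varphi_i\varphi_j}$. Antiperiodicity in $x$ reverses the sign of the coupling on the bonds crossing the line $x=0$, which we call the seam.

On the lattice torus $(L,T)$, consider two-component spins $\Phi_i=(\varphi_i,\varphi_i')$ with weight $\varrho(\varphi_i)\varrho(\varphi_i')$. Give the weight $e^{\Phi_i\cdot\Phi_j}$ to the bonds off the seam, and $e^{\Phi_i\cdot O\Phi_j}$ to those on the seam, oriented from left to right. Let
\[
O_1=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad O_2=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
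\]
For $O=O_1$ the components decouple, and the partition function is $Z(L,T)Y(L,T)$. For $O=O_2$ they are joined into one torus of length $2L$ with one reversed seam, and the partition function is $Y(2L,T)$.

Pass to the variables $u_i=(\varphi_i+\varphi_i')/\sqrt2$ and $v_i=(\varphi_i-\varphi_i')/\sqrt2$. The single-site weight is even in $u_i$ and in $v_i$ separately, so every monomial has a nonnegative integral. Off the seam the coupling is $u_iu_j+v_iv_j$. On the seam it is $u_iv_j+v_iu_j$ for $O_1$, and $-u_iv_j+v_iu_j$ for $O_2$.

Expand all bond weights in power series, which is allowed by the quartic decay. For $O_1$ every term is nonnegative. For $O_2$ the same terms occur, with signs. This proves the inequality. \qed

\section{A finite-size criterion}
Let $(\mathbf H_L)$ be a family of self-adjoint operators such that $\Z(L,T)=\Tr e^{-T\mathbf H_L}$ is finite and symmetric in $L$ and $T$. Let $E_L$ be the lowest eigenvalue of $\mathbf H_L$, and put
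\[
x(L,T)=e^{TE_L}\Z(L,T)-1,\qquad P(L,T)=\log\frac{\Z(L,T)^2}{\Z(L,2T)}\ge0 .
\]

\begin{lem}\label{criterion}
If $P(2\tau,\tau)\le e^{-8}/27$, then
\[
x(L,s)\le e^{-8s/\tau}\qquad\mbox{for all }L=2^{n+1}\tau,\ n\ge0,\ s\ge L/2 .
\]
\end{lem}
\proof
The number $x(L,T)$ is a sum of $T$-th powers of numbers in $[0,1]$. Hence it is nonincreasing in $T$, and $x(L,\theta T)\le x(L,T)^\theta$ for $\theta\ge1$. Since
\[
P(L,T)=2\log(1+x(L,T))-\log(1+x(L,2T)),
\]
we have $\log(1+x)\le P\le2x$. Consequently,
\begin{equation}\label{square}
P(L,2T)\le2\big(e^{P(L,T)}-1\big)^2\le3P(L,T)^2\qquad\mbox{if }P(L,T)\le\tfrac1{10}.
\end{equation}
The symmetry of $\Z$ gives the identity
\[
P(2L,T)=2P(L,T)-2P(T,L)+P(2T,L).
\]
Let $P_n=P(2T,T)$ with $T=2^n\tau$, and assume $P_n\le e^{-8}/27$. The identity with $L=2T$, together with (\ref{square}), yields
\[
P(4T,T)\le2P_n+P(2T,2T)\le3P_n .
\]
A second use of (\ref{square}) gives $P_{n+1}=P(4T,2T)\le27P_n^2$. By induction, $27P_n\le\exp(-8\cdot2^n)$. Thus $x(2^{n+1}\tau,2^n\tau)\le\exp(-8\cdot2^n)$, and we conclude by taking $\theta=s/(2^n\tau)$. \qed

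\end{document}
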